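\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\B}{\mathbb B^2}
\newcommand{\dV}{\,dV_{\mathbb B^2}}

\begin{document}

\title[Quantization and the best Moser-Trudinger constant]{Quantization without
energy bounds and the best Moser-Trudinger constant in the Poincar\'e disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study all positive finite energy solutions of
$-\Delta_{\B}u=\lambda ue^{u^2}$, $0<\lambda<\frac14$, in the Poincar\'e disk.
Their quantization was known under a uniform bound on the Dirichlet energy. We
remove this hypothesis and show that, for every solution, $\max u$ is comparable
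to $\lambda^{-1/2}$ and the energy is comparable to $(1-4\lambda)^{-1/2}$. We find
the second term of the energy as $\lambda\to0$, and show that as
$\lambda\to\frac14$ the solutions accumulate at nonzero solutions of infinite
energy. We also settle the open problem of extremals for the Moser-Trudinger
inequality in the Poincar\'e disk: for every $0<\alpha\le4\pi$,
\[
\sup_{\|\nabla_{\B}u\|_{L^2}\le1}\int_{\B}\big(e^{\alpha u^2}-1\big)\dV=4\alpha ,
\]
and the supremum is never attained. In particular the best constant in the
critical inequality is $16\pi$.
\end{abstract}

\maketitle
{\small\noindent{\bf Keywords:} Moser-Trudinger equations; Poincar\'e disk;
Quantization; Best constant; Extremals.}

\section{Introduction}

Let $\B$ be the unit disk with the metric $4(1-|x|^2)^{-2}|dx|^2$, and let
$\rho(x)$ be the geodesic distance from $x$ to the origin. The subject of this
paper is the problem
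\begin{equation}\label{eq}
\left\{
\begin{aligned}
&-\Delta_{\B}u=\lambda ue^{u^2},\quad u>0\quad\text{in }\B,\\
&u\in W^{1,2}(\B),\quad u\to0\ \text{ as }\rho(x)\to\infty,
\end{aligned}
\right.
\end{equation}
with $0<\lambda<\frac14$, together with the functionals
\[
E(u)=\int_{\B}|\nabla_{\B}u|^2\dV,\qquad F(u)=\int_{\B}\big(e^{u^2}-1\big)\dV .
\]
For the existence of solutions see \cite{GK} and \cite[Section 4]{CHLPW}. After a
M\"obius transformation, a solution is radially decreasing about the origin (see
Section \ref{s2}). We then call it \emph{centered}.

We begin with the earlier work. On bounded planar domains, Druet \cite{D} proved
that solutions of bounded energy lose energy in multiples of $4\pi$, and Druet and
Thizy \cite{DT} refined this description. The energy bound is now known to be
automatic on the Euclidean disk (Malchiodi and Martinazzi \cite{MaM}), on
hyperbolic balls of finite radius (Chen, Lu, Xue and Zhu \cite{CLXZ}), and on
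smooth bounded simply connected domains (Hu, Wu and Zou \cite{HWZ}). For the whole
Poincar\'e disk, Chen, Hua, Lu, Peng and Wang \cite[Theorem 1.1]{CHLPW} obtained
the following result.

\medskip
\noindent\textbf{Theorem A.}
Let $u_k$ be centered solutions of \eqref{eq} with $\lambda_k\to\lambda_0$, and
\emph{assume that $E(u_k)\le M_0$ for a fixed $M_0$}. Along a subsequence:

(i) if $\lambda_0=0$, then $u_k$ blows up at the origin and its energy
concentrates there with mass $4\pi$;

(ii) if $0<\lambda_0<\frac14$, then $u_k$ converges in $W^{1,2}(\B)$ to a solution;

(iii) if $\lambda_0=\frac14$, then $u_k\to0$ in $C^2$.
\medskip

Our first theorem needs no bound on the energy, and gives the exact behavior at
both ends of the interval.

\begin{theorem}\label{thm1}
There is an absolute constant $C$ such that every solution of \eqref{eq}, for
every $0<\lambda<\frac14$, satisfies
\begin{equation}\label{apriori}
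C^{-1}\le\lambda\|u\|_{L^\infty}^2\le C,\qquad
C^{-1}\le\sqrt{1-4\lambda}\;E(u)\le C .
\end{equation}
Let $u_k$ be any centered solutions with $\lambda_k\to\lambda_0$, and put
$c_k=u_k(0)$.

(i) If $\lambda_0=0$, then $\lambda_kc_k^2\to1/e$, $F(u_k)\to4\pi e$, and
\begin{equation}\label{expansion}
E(u_k)=4\pi+4\pi\Big(1+\frac{\pi^2}{3e}\Big)c_k^{-4}+o(c_k^{-4}).
\end{equation}
Both $|\nabla_{\B}u_k|^2\dV$ and $\lambda_ku_k^2e^{u_k^2}\dV$ converge weakly to
$4\pi\delta_0$, and $c_ku_k\to-2\ln|x|$ locally uniformly in $\B\setminus\{0\}$.

(ii) If $0<\lambda_0<\frac14$, then a subsequence converges in $W^{1,2}(\B)$ and
in $C^2_{\rm loc}(\B)$ to a solution of \eqref{eq} with $\lambda=\lambda_0$.

(iii) If $\lambda_0=\frac14$, then a subsequence converges uniformly and in
$C^2_{\rm loc}(\B)$ to a positive solution $u_0$ of
$-\Delta_{\B}u_0=\frac14u_0e^{u_0^2}$. The limit
$L=\lim_{\rho\to\infty}e^{\rho/2}u_0$ exists in $(0,\infty)$, and along this
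subsequence
\[
\sqrt{1-4\lambda_k}\;E(u_k)\to\frac{\pi L^2}{4}.
\]
\end{theorem}

\begin{remark}\label{rem1}
(a) By \eqref{apriori}, no sequence satisfies the hypotheses of Theorem A(iii).
Divergence of the energy was known for least energy solutions, without a rate
\cite[Proposition 4.7]{CHLPW}.

(b) Formula \eqref{expansion} sharpens the lower bound
$4\pi+4\pi c_k^{-4}+o(c_k^{-4})$ of \cite[Lemma 4.5]{CHLPW}. For expansions of this
kind on bounded domains see \cite{MM,Th}.

(c) The limit $1/e$ in (i) corrects the value $1$ in
\cite[Proposition 5.1]{CHLPW}. In that proof the corrector $w_0$ is evaluated at
$\delta$ instead of $\delta/r_\lambda$, and
$c_\lambda^{-2}w_0(\delta/r_\lambda)\to-1$ accounts for the difference.

(d) It follows from Theorem \ref{thm1} that the centered solutions of a given
energy $\Lambda$ form a compact set, which is empty when $\Lambda$ is small.
\end{remark}

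The proof of Theorem \ref{thm1} rests on one monotone quantity (Lemma
\ref{lem-mono}), in the spirit of the ODE estimates of Atkinson and Peletier
\cite{AP}. It controls a solution between the bubble and the outer region with no
information on the energy.

We turn to the Moser-Trudinger inequality. Mancini and Sandeep \cite{MS} and
Adimurthi and Tintarev \cite{AT} proved that $F$ is bounded on $\{E\le4\pi\}$; see
\cite{MST} for related variational problems. Whether the supremum is attained has
remained open, as recorded in \cite[Remark 1.4]{CHLPW}. On the Euclidean disk it
is attained, by the theorem of Carleson and Chang \cite{CC}. Li and Sun \cite{LS}
have recently shown with computer assistance that this extremal is unique up to
sign, and have enclosed the best constant numerically. On $\mathbb R^2$, Ishiwata
\cite{I} showed that vanishing prevents attainment for small exponents under the
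full Sobolev norm; see \cite{CZZ} for the scale invariant inequality. In the
Poincar\'e disk we can compute the supremum exactly, up to and including the
critical exponent.

\begin{theorem}\label{thm2}
For every $u\in W^{1,2}(\B)$ with $0<E(u)\le4\pi$,
\begin{equation}\label{sharp}
\int_{\B}\big(e^{u^2}-1\big)\dV<4\int_{\B}|\nabla_{\B}u|^2\dV .
\end{equation}
For each $0<\Lambda\le4\pi$ one has $\sup_{E(u)\le\Lambda}F(u)=4\Lambda$, and the
supremum is not attained.
\end{theorem}

Thus $u^2$ may be replaced by $e^{u^2}-1$ in the sharp Poincar\'e inequality, on
the whole Moser ball, with no loss in the constant. The proof has two steps.

\medskip
\noindent\textbf{Step 1.} Young's inequality turns \eqref{sharp} into a lower bound
for the entropy of any potential whose Riccati equation blows up. Entropy duality
for Moser's functional is also the starting point of \cite{LS}, where it is
combined with monotone transport.

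\medskip
\noindent\textbf{Step 2.} We prove the entropy bound by the classical verification
method of optimal control. The new ingredient is the explicit function \eqref{U},
which is a subsolution of the associated Hamilton-Jacobi equation and has exactly
the required boundary value. No numerical computation is involved.
\medskip

Hardy's inequality in convex planar domains improves in the same way. For earlier
inequalities of Hardy-Moser-Trudinger type in such domains, with constants that are
not explicit, see \cite{LY}.

\begin{corollary}\label{cor}
Let $\Omega\ne\mathbb R^2$ be a convex domain and
$d(x)=\operatorname{dist}(x,\partial\Omega)$. If $u\in C_c^\infty(\Omega)$ and
$\int_\Omega|\nabla u|^2dx\le4\pi$, then
\[
\int_\Omega\frac{e^{u^2}-1}{d(x)^2}\,dx\le4\int_\Omega|\nabla u|^2dx .
\]
The constant $4$ is optimal. For simply connected $\Omega\ne\mathbb R^2$ the
inequality holds with $16$ in place of $4$.
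\end{corollary}

We neither use nor extend the uniqueness theorem for small $\lambda$ in
\cite{CHLPW}. Uniqueness for all $\lambda$ is not settled here, which is why
subsequences appear in Theorem \ref{thm1}(ii) and (iii).

Section \ref{s2} lists the facts we quote and reduces the problem to the half-line.
Theorem \ref{thm1} is proved in Section \ref{s3}, and Theorem \ref{thm2} and
Corollary \ref{cor} in Section \ref{s4}. Appendix \ref{sa} contains the decay
estimate used in both sections.

\medskip
\noindent{\bf Notations.} $W^{1,2}(\B)$ is the completion of $C_c^\infty(\B)$ in the
norm $E^{1/2}$. The letter $C$ denotes positive constants, not always the same. For
$0<\lambda\le\frac14$ we write
\[
\gamma=\tfrac12\big(1+\sqrt{1-4\lambda}\big),\qquad\text{so that}\quad
\lambda=\gamma(1-\gamma).
\]

\section{Auxiliary facts}\label{s2}

\subsection{Known results}
We use the following three facts.

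(P) One has $\int_{\B}u^2\dV\le4E(u)$ on $W^{1,2}(\B)$, and the constant $4$ is
optimal.

(S) Every solution of \eqref{eq} with $0<\lambda<\frac14$ is a strictly decreasing
function of the distance to some point of $\B$ \cite[Proposition 2.1]{CHLPW}.

(R) The radially decreasing rearrangement $u^*$ of $|u|$ with respect to
$dV_{\B}$ satisfies $F(u^*)=F(u)$ and $E(u^*)\le E(u)$ \cite[Chapter 7]{B}.

\subsection{Reduction to the half-line}
Radial functions will be regarded as functions of $t=-2\ln|x|\in(0,\infty)$. The
origin corresponds to $t=\infty$, and $t\sim4e^{-\rho}$ as $\rho\to\infty$. Put
\[
a=1-e^{-t},\qquad\phi=\frac1{e^t-1},\qquad K=\frac1{4\sinh^2(t/2)} .
\]
Then
\begin{equation}\label{weights}
\begin{gathered}
K=-\phi'=\phi(1+\phi)=\frac\phi a=\frac{e^{-t}}{a^2},\qquad
K'=-(1+2\phi)K,\qquad(\ln a)'=\phi,\\
e^{-t}\le K\le t^{-2},\qquad\int_0^\infty t^2K\,dt=\frac{\pi^2}3 .
\end{gathered}
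\end{equation}
For radial $u$,
\[
E(u)=4\pi\int_0^\infty u'^2dt,\qquad F(u)=4\pi\int_0^\infty K\big(e^{u^2}-1\big)dt .
\]

\subsection{Centered solutions}
Let $u$ be a centered solution, let $c=\max u$, and put
\[
p=u',\qquad m=\lambda Ke^{u^2},\qquad r=u/p .
\]
Then $u''=-mu$, and $u$ is concave and increases from $u(0+)=0$ to $u(\infty)=c$.
Moreover
\begin{equation}\label{riccati}
p(t)=\int_t^\infty mu,\qquad r'=1+mr^2,\qquad(\ln p)'=-mr .
\end{equation}
By Lemma \ref{lem-decay},
\begin{equation}\label{origin}
r(t)/t\to1/\gamma\quad\text{and}\quad u(t)p(t)\to0\qquad\text{as }t\to0 .
\end{equation}
Hence $E(u)=4\pi\int_0^\infty mu^2dt$. Together with (P), this gives
\begin{equation}\label{lower}
\lambda e^{c^2}\ge\tfrac14 .
\end{equation}

\section{Quantization analysis without an energy bound}\label{s3}

The main work in this section is the description of blow-up.

\begin{proposition}\label{pro-blow}
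Let $u_k$ be centered solutions with $0<\lambda_k<\frac14$ and $c_k\to\infty$. Then
$\lambda_k\to0$, and all the conclusions of Theorem \ref{thm1}(i) hold.
\end{proposition}

We omit the index $k$ and introduce
\[
M(t)=\int_t^\infty m,\qquad\bar u=\frac pM,\qquad\nu=\frac mM,\qquad
W=\frac{p^2}M=p\bar u=M\bar u^2 .
\]
By \eqref{riccati}, $\bar u(t)$ is the mean of $u$ over $(t,\infty)$ for the measure
$m\,dt$. So $u<\bar u<c$, and $\bar u$ is increasing.

\begin{lemma}\label{lem-mono}
Let $\omega=\nu+W-1$ and $\Theta=\ln(M/\lambda)+t-cu$. Then $0\le\omega\le2\phi$, and
\begin{gather}
\Theta(t)=\int_t^\infty\big(\omega+p(c-\bar u)\big),\qquad
0\le\Theta\le2\ln\frac1a+\frac{(c-u)^2}2,\label{theta}\\
\nu=a^{-2}e^{-u(c-u)-\Theta}\le a^{-2}e^{-u(c-u)}.\label{nu}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{weights}, $(m+p^2)'=-(1+2\phi)m$. Hence
$\omega M=2\int_t^\infty\phi m\in[0,2\phi M]$. Next,
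\[
\Theta'=1-\nu-cp=W-\omega-cp=-\omega-p(c-\bar u).
\]
Since $M\sim\lambda e^{c^2-t}$ as $t\to\infty$, we have $\Theta(\infty)=0$. This
gives the identity in \eqref{theta}, and the bounds follow from $u<\bar u<c$.
Finally, $a^2\nu=\lambda e^{u^2-t}/M=e^{u^2-cu-\Theta}$.
\end{proof}

\begin{lemma}\label{lem-neck}
Define $T$ by $u(T)=c/2$. If $c$ is large, then
\begin{gather}
\lambda\le Cc^{-2},\qquad c^2/C\le T\le c^2,\qquad
|W(T)-1|\le Ce^{-c^2/C},\label{neck1}\\
m\le Cc^{-2}(1+t^{-2})e^{-t/4},\qquad r\le Ct\qquad\text{on }(0,T],\label{neck2}
\end{gather}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Define $t_*$ by $u(t_*)=c-1/c$, so that $T<t_*$. On $(t_*,\infty)$ we have
$u^2\ge c^2-2$, and \eqref{lower} gives $mu\ge ce^{-t}/C$. Integrating twice, we get
$1/c\ge ce^{-t_*}/C$. Thus $t_*\to\infty$ as $c\to\infty$.

By Lemma \ref{lem-mono}, $\nu(t_*)\le e^{-1}+o(1)$ and $\omega(t_*)=o(1)$. Hence
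$\frac12\le W(t_*)\le2$. Since $M=W/\bar u^2$, $p=W/\bar u$ and $p$ is decreasing,
\[
M(t_*)\le\frac3{c^2},\qquad\text{and}\qquad
p\ge\frac1{2c},\quad u\ge\frac t{2c}\quad\text{on }(0,t_*].
\]
In particular $dt\le2c\,du$ on $(0,t_*]$, and \eqref{nu} yields
\[
\ln\frac{M(1)}{M(t_*)}=\int_1^{t_*}\nu\,dt\le Cc\int_0^ce^{-u(c-u)}du\le C .
\]
Therefore
\begin{equation}\label{M1}
\lambda\phi(1)e^{u(1)^2}\le M(1)\le Cc^{-2},\qquad p(1)\le cM(1)\le C/c .
\end{equation}
This proves the bound for $\lambda$, and shows that $t^2m\le Cc^{-2}$ on $(0,1]$.

By \eqref{origin}, $r<2t$ near $t=0$. As long as $r\le2t$ and $t\le1$, we have
$r'\le1+Cc^{-2}<2$. Hence $r\le2t$ on all of $(0,1]$, and $u(1)\le2p(1)\le C/c$. By
concavity, $u\le Ct/c$ for $t\ge1$. Combined with the lower bounds for $u$ and $p$,
this gives $c^2/C\le T\le c^2$ and $r\le Ct$ on $[1,T]$.

On $[1,T]$ we have $u(c-u)\ge cu/2\ge t/4$. So $\nu\le Ce^{-t/4}$ and
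$m\le\nu M(1)\le Cc^{-2}e^{-t/4}$ there. The bound for $W(T)-1=\omega(T)-\nu(T)$
follows as well.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{pro-blow}}]
By \eqref{neck1}, $\lambda\to0$.

\emph{Step 1. The region $t\ge T$.} Use $v=c(c-u)\in(0,c^2/2]$ as the variable. Then
\[
c^2m\,dt=\frac{c\,\nu}{\bar u}\,|dv| .
\]
By \eqref{theta} and \eqref{nu}, the density $c\nu/\bar u$ is at most $Ce^{-v/2}$
and converges to $e^{-v}$ for each fixed $v$. Dominated convergence gives
\begin{equation}\label{moments}
c^2\int_T^\infty mv^j\,dt\to j!\qquad(j=0,1,2).
\end{equation}
The same limits hold with $T$ replaced by the point where $u=\theta c$, for any fixed
$\theta\in[\frac12,1)$. At that point we therefore have $c(c-\bar u)\to1$. In
particular
\begin{equation}\label{atT}
c^2M(T)\to1,\qquad c\bar u(T)=c^2-1+o(1),\qquad
cp(T)=\frac{cW(T)}{\bar u(T)}\to1 .
\end{equation}
The exponential distribution has variance $1$. Hence \eqref{moments} also gives
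\begin{equation}\label{inner}
\int_T^\infty mu^2dt=W(T)+\int_T^\infty m\big(u-\bar u(T)\big)^2dt
=1+c^{-4}+o(c^{-4}).
\end{equation}

\emph{Step 2. The region $t\le T$.} By \eqref{riccati} and \eqref{neck2}, for
$0<t\le T$,
\begin{equation}\label{outer}
\begin{gathered}
0\le r(t)-t=\int_0^tmr^2\le Cc^{-2},\\
0\le\ln\frac{p(t)}{p(T)}=\int_t^Tmr\le Cc^{-2}\Big(1+\ln^+\frac1t\Big).
\end{gathered}
\end{equation}
Thus $cp(t)\to1$ and $cu(t)=cr(t)p(t)\to t=-2\ln|x|$, locally uniformly in
$(0,\infty)$. Moreover $cu\le Ct(1+t^{-1/4})$ on $(0,T]$.

\emph{Step 3. The relation between $\lambda$ and $c$.} Since $\bar u$ is increasing,
$c(c-\bar u)$ is bounded on $[T,\infty)$ by \eqref{atT}. Writing $u=\theta c$ in
\eqref{theta} and using Step 1, we find
\[
\Theta(T)=o(1)+\int_{1/2}^1c(c-\bar u)\,d\theta\to\frac12 .
\]
On the other hand, \eqref{outer}, \eqref{neck1} and \eqref{atT} give
\[
T=r(T)+o(1)=\frac{c\bar u(T)}{2W(T)}+o(1)=\frac{c^2}2-\frac12+o(1).
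\]
Since $\Theta(T)=\ln(M(T)/\lambda)+T-c^2/2$, it follows that $M(T)/\lambda\to e$. By
\eqref{atT}, $\lambda c^2\to1/e$.

\emph{Step 4. The energy.} By Steps 2 and 3, $c^4mu^2\to t^2K/e$ pointwise. On
$(0,T]$ this function is at most $C(1+t^2)(1+t^{-1/2})e^{-t/4}$. Hence
\begin{equation}\label{outerenergy}
c^4\int_0^Tmu^2dt\to\frac{\pi^2}{3e}.
\end{equation}
Adding \eqref{inner} proves \eqref{expansion}.

For fixed $t$, both $\int_0^tmu^2$ and $\int_0^tp^2=u(t)p(t)+\int_0^tmu^2$ tend to
$0$. This proves that the two measures converge to $4\pi\delta_0$. Finally, by
\eqref{outerenergy},
\[
\frac{\lambda F(u)}{4\pi}=M(T)-\lambda\phi(T)+\int_0^Tm\big(1-e^{-u^2}\big)dt
=M(T)+o(\lambda).
\]
So $F(u)\to4\pi e$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
\textbf{Case 1:} $\lambda_0=0$. By \eqref{lower}, $c_k\to\infty$, and Proposition
\ref{pro-blow} applies.

\medskip
Now let $\lambda_0>0$. By Proposition \ref{pro-blow} the $c_k$ are bounded, and we may
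assume that $c_k\to c_0\ge0$. By elliptic estimates, a subsequence of $v_k=u_k/c_k$
converges in $C^2_{\rm loc}(\B)$ to a radial solution of
$-\Delta_{\B}v_0=\lambda_0v_0e^{c_0^2v_0^2}$ with maximum $1$. It is positive by the
maximum principle.

Lemma \ref{lem-decay} applies to all $u_k$ with the same $\delta$, $t_0$ and $C$.
Evaluating \eqref{decay} at $t_0$ shows that $A_k/c_k$ stays between two positive
constants. So we may assume that $A_k/c_k\to\tilde A>0$, and then
\begin{equation}\label{v0}
v_0=\tilde At^{\gamma_0}\big(1+O(t^\delta)\big),\qquad
v_0'=\tilde At^{\gamma_0-1}\big(\gamma_0+O(t^\delta)\big)\qquad\text{as }t\to0 .
\end{equation}

We claim that $c_0>0$. Otherwise $v_0''=-\lambda_0Kv_0$. By \eqref{weights}, the
function $\psi=a^{\gamma_0}$ satisfies $\psi''=-(\lambda_0K+\gamma_0^2\phi)\psi$. So
the Wronskian $v_0'\psi-v_0\psi'$ has the positive derivative
$\gamma_0^2\phi\psi v_0$. But it tends to $0$ as $t\to\infty$, and by \eqref{v0} it is
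$O(t^{2\gamma_0-1+\delta})$ as $t\to0$. This contradiction proves the claim.

Thus $u_k\to u_0:=c_0v_0>0$ in $C^2_{\rm loc}(\B)$, and $A_k\to A_0:=c_0\tilde A>0$.
The convergence is uniform, because $u_k\le Ct^{1/2}$ on $(0,t_0]$.

\medskip
\textbf{Case 2:} $0<\lambda_0<\frac14$. There is $\gamma'>\frac12$ such that
$|u_k'|\le Ct^{\gamma'-1}$ on $(0,t_0]$ for all large $k$. By dominated convergence,
$u_k\to u_0$ in $W^{1,2}(\B)$.

\medskip
\textbf{Case 3:} $\lambda_0=\frac14$. By \eqref{decay},
\[
\frac{E(u_k)}{4\pi}=A_k^2\gamma_k^2\,\frac{t_0^{2\gamma_k-1}}{2\gamma_k-1}+O(1),
\qquad2\gamma_k-1=\sqrt{1-4\lambda_k}.
\]
Hence $\sqrt{1-4\lambda_k}\,E(u_k)\to\pi A_0^2$. Since
$u_0\sim A_0t^{1/2}\sim2A_0e^{-\rho/2}$, we have $L=2A_0$, and (iii) follows.

\medskip
By (S) and the three cases, every sequence of solutions has a subsequence along which
$\lambda\|u\|_{L^\infty}^2$ and $\sqrt{1-4\lambda}\,E(u)$ have finite positive limits.
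This proves \eqref{apriori}.
\end{proof}

\section{The best constant and nonexistence of extremals}\label{s4}

Along with Theorem \ref{thm2}, we prove a lower bound for the action of solutions.

\begin{proposition}\label{pro-action}
Every centered solution of \eqref{eq} with $0<\lambda<\frac14$ satisfies
\[
E(u)-\lambda F(u)>4\pi(1-4\lambda).
\]
\end{proposition}

Fix $0<\lambda<\frac14$. For $m,k>0$ let $\Phi(m,k)=m\ln(m/k)-m+k\ge0$. Young's
inequality reads
\begin{equation}\label{young}
mq\le\Phi(m,k)+k(e^q-1)\qquad(q\in\mathbb R).
\end{equation}
For $r>0$ and $0\le\xi\le1$, put
\[
R=r(1-\xi^2),\qquad y=e^{R/2},\qquad s=\frac{y-1}{1+\xi},\qquad
G(r,\xi)=4s(s+2).
\]
Define
\begin{equation}\label{U}
U(t,r)=\max_{0\le\xi\le1}\big\{1-\xi^2-\lambda\phi(t)\,G(r,\xi)\big\}.
\end{equation}
The function $U$ is locally Lipschitz on $(0,\infty)^2$, and the choice $\xi=1$ shows
that $U\ge0$.

\begin{lemma}\label{lem-ends}
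One has $U(t,r)\le(t+\ln\frac1\lambda)/r$. If $t\to0$ and $r/t\to1/\gamma$, then
$\liminf U(t,r)\ge1-4\lambda$.
\end{lemma}

\begin{proof}
We have $G\ge(1+2s)^2-1\ge e^R-1$. At a maximum point in \eqref{U} we have
$\lambda\phi G\le1$, so $e^R\le1+(e^t-1)/\lambda\le e^t/\lambda$. Since
$U\le1-\xi^2=R/r$, the first claim follows.

For the second claim take $\xi=2(1-\gamma)$. Then $\phi G\to4(1-\xi)/\gamma$, and
\[
1-\xi^2-\frac{4\lambda(1-\xi)}\gamma=(1-\xi)^2=(2\gamma-1)^2=1-4\lambda .\qedhere
\]
\end{proof}

The next lemma is the Hamilton-Jacobi inequality.

\begin{lemma}\label{lem-HJ}
Suppose that $0<U(t,r)\le1-4\lambda$. Let $\xi$ be a maximum point in \eqref{U}, and
let $q=\lambda\phi\,r^2\,\partial_rG(r,\xi)$. Then
\[
G-a\,\partial_rG>e^q-1 .
\]
\end{lemma}

\begin{proof}
Put
\[
Z=1+s,\qquad B=\frac{\xi(r\xi y+s)}{1+\xi},\qquad J=\xi(1+\xi s).
\]
Using $y=1+(1+\xi)s$, we compute
\[
G=4(Z^2-1),\qquad\partial_rG=4(1-\xi)yZ=4Z(Z-J),\qquad
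\partial_\xi G=-8Z\,\frac{r\xi y+s}{1+\xi}.
\]
We have $\xi\ne1$ because $U>0$, and $\xi\ne0$ because $\partial_\xi G(r,0)<0$. So the
maximum is interior, and
\begin{equation}\label{stat}
\xi^2=4\lambda\phi ZB .
\end{equation}
We shall prove that
\begin{equation}\label{two}
G-a\,\partial_rG\ge(1+2\xi s)^2-1\qquad\text{and}\qquad1+2\xi s>e^{q/2}.
\end{equation}

\emph{Step 1. The first inequality.} The hypothesis $U\le1-4\lambda$ says that
$\xi^2+\lambda\phi G\ge4\lambda$. By \eqref{stat}, this is
$Z(Z+B)\ge1+1/\phi=e^t$. Hence $a\le1-\frac1{Z(Z+B)}$. As $\partial_rG>0$, we obtain
\[
\frac{G-a\,\partial_rG}4\ge Z^2-1-Z(Z-J)+\frac{Z-J}{Z+B}
=sJ+\frac{sJ-B(1-J)}{Z+B}.
\]
From $R\le2\sinh(R/2)=y-1/y$ we get
\[
r(1-\xi)y=\frac{Ry}{1+\xi}\le\frac{y^2-1}{1+\xi}=s\big(2+(1+\xi)s\big).
\]
Since $J\ge\xi$, it follows that
\[
B(1-J)\le B(1-\xi)
\le\frac{\xi s}{1+\xi}\Big[\xi\big(2+(1+\xi)s\big)+1-\xi\Big]=sJ .
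\]
Therefore $G-a\,\partial_rG\ge4sJ=(1+2\xi s)^2-1$.

\emph{Step 2. The second inequality.} By \eqref{stat}, $q=r^2\xi^2(1-\xi)y/B$. This can
be written as
\[
\frac{R^2}q=R+\frac{1-\xi}\xi\Big(1-\frac1y\Big).
\]
Hence $0<q<R$. With $d=R-q$, and using that $\sinh z/z$ is increasing,
\begin{align*}
\frac{1-\xi}{2\xi}\Big(1-\frac1y\Big)=\frac d2\cdot\frac Rq
&<2\sinh\frac d4\cdot\frac{\sinh(R/4)}{\sinh(q/4)}\\
&=\frac{(1-e^{-d/2})(y-1)}{e^{q/2}-1}
=\frac{y-e^{q/2}}{e^{q/2}-1}\Big(1-\frac1y\Big).
\end{align*}
Dividing by $1-1/y$ and adding $1$ gives
\[
\frac{1+\xi}{2\xi}<\frac{y-1}{e^{q/2}-1},
\]
that is, $e^{q/2}-1<2\xi s$. This proves \eqref{two}, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem-entropy}
Let $0\le t_1<t_2\le\infty$. Let $m$ be any positive continuous function on
$(t_1,t_2)$, and let $r>0$ solve $r'=1+mr^2$ there, with $r(t)/(1+t)\to\infty$ as
$t\uparrow t_2$. If
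\[
\ell:=\min\Big\{1-4\lambda,\ \liminf_{t\downarrow t_1}U(t,r(t))\Big\}>0,
\]
then $\int_{t_1}^{t_2}\Phi(m,\lambda K)\,dt>\ell$.
\end{lemma}

\begin{proof}
The function $f(t)=\min\{U(t,r(t)),1-4\lambda\}$ is locally Lipschitz. It has lower
limit $\ell$ at $t_1$, and by Lemma \ref{lem-ends} it tends to $0$ at $t_2$. So the
open set $O=\{0<f<1-4\lambda\}$ is not empty. Outside $O$ we have $f'=0$ almost
everywhere.

Let $t\in O$ be a point where $f$ is differentiable, and let $\xi$ be a maximum point
in \eqref{U} at $(t,r(t))$. With this $\xi$ fixed, the function
$\tau\mapsto1-\xi^2-\lambda\phi(\tau)G(r(\tau),\xi)$ touches $f$ from below at $t$. The
two derivatives are therefore equal, and
\[
f'=\lambda KG-\lambda\phi\,\partial_rG\,(1+mr^2)=\lambda K(G-a\,\partial_rG)-mq .
\]
By Lemma \ref{lem-HJ} and \eqref{young},
\[
f'>\lambda K(e^q-1)-mq\ge-\Phi(m,\lambda K).
\]
Thus $f'+\Phi(m,\lambda K)$ is nonnegative almost everywhere, and positive almost
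everywhere on $O$. Integration gives the result.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{pro-action}}]
Take $m=\lambda Ke^{u^2}$ and $r=u/p$ on $(0,\infty)$. By \eqref{riccati}, $r$ solves
the Riccati equation and grows like $e^t$ at infinity. By \eqref{origin} and Lemma
\ref{lem-ends}, $\ell=1-4\lambda$. Lemma \ref{lem-entropy} gives
\[
1-4\lambda<\int_0^\infty\big(mu^2-\lambda K(e^{u^2}-1)\big)dt
=\frac{E(u)-\lambda F(u)}{4\pi}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
\emph{Step 1. If $E(u)\le4\pi$, then $F(u)\le16\pi$.} By density, Fatou's lemma and (R),
we may assume that $u$ is radial, nonnegative, bounded and continuous, and that it
vanishes for small $t$. Suppose that $F(u)>16\pi$, and put
\[
N=\int_0^\infty Ku^2e^{u^2}dt,\qquad H=N-\frac{F(u)}{4\pi}\ge0 .
\]
Then $N>H+4$, so we can choose $\lambda$ with
\begin{equation}\label{choice}
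H+4<\frac1\lambda<N .
\end{equation}
In particular $0<\lambda<\frac14$. Let $m=\lambda Ke^{u^2}$, so that
$\int_0^\infty\Phi(m,\lambda K)\,dt=\lambda H$.

Take $\varepsilon>0$ so small that $u=0$ on $(0,\varepsilon]$. Let $r$ solve
$r'=1+mr^2$ for $t\ge\varepsilon$, with $r(\varepsilon)=\varepsilon/\gamma$. Picone's
identity reads
\[
u'^2-mu^2=\Big(u'-\frac ur\Big)^2+\Big(\frac{u^2}r\Big)' .
\]
If $r$ existed on all of $[\varepsilon,\infty)$, this would give
$\lambda N=\int mu^2\le\int u'^2\le1$, contrary to \eqref{choice}. So $r$ tends to
$+\infty$ at a finite time. For small $\varepsilon$, Lemmas \ref{lem-ends} and
\ref{lem-entropy} give
\[
\lambda H\ge\min\{1-4\lambda,\ U(\varepsilon,\varepsilon/\gamma)\}.
\]
Letting $\varepsilon\to0$, we obtain $\lambda H\ge1-4\lambda$. This contradicts
\eqref{choice}.

\emph{Step 2. Strict inequality.} If $\theta=E(u)/4\pi\in(0,1)$, then the strict
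convexity of the exponential and Step 1 give
\[
F(u)<\theta F(u/\sqrt\theta)\le16\pi\theta=4E(u).
\]
It remains to exclude the case $E(u)=4\pi$, $F(u)=16\pi$. In that case (R) and the
inequality just proved show that $E(u^*)=4\pi$ and $F(u^*)=16\pi$. So $u^*$ maximizes
the $C^1$ functional $F$ on the sphere $\{E=4\pi\}$. By the Lagrange multiplier rule,
elliptic regularity and the maximum principle, $u^*$ is a centered solution of
\eqref{eq}, with
\[
\lambda=\frac{E(u^*)}{\int_{\B}(u^*)^2e^{(u^*)^2}\dV}<\frac{E(u^*)}{F(u^*)}=\frac14 .
\]
But then $E(u^*)-\lambda F(u^*)=4\pi(1-4\lambda)$, which contradicts Proposition
\ref{pro-action}. This proves \eqref{sharp}.

\emph{Step 3. The value of the supremum.} Since $F(u)\ge\int_{\B}u^2\dV$, the optimality
in (P) gives $\sup_{E\le\Lambda}F\ge4\Lambda$. By \eqref{sharp}, equality holds for
$\Lambda\le4\pi$, and the supremum is not attained.
\end{proof}

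\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
Let $\varrho_\Omega^2|dx|^2$ be the complete conformal metric of curvature $-1$ on
$\Omega$. By the Riemann mapping theorem and the conformal invariance of the Dirichlet
integral, Theorem \ref{thm2} gives
\[
\int_\Omega\big(e^{u^2}-1\big)\varrho_\Omega^2\,dx\le4\int_\Omega|\nabla u|^2dx .
\]
Koebe's theorem gives $\varrho_\Omega\ge1/(2d)$. If $\Omega$ is convex, comparison with
the supporting half-plane at a nearest boundary point gives $\varrho_\Omega\ge1/d$. In
the convex case $4$ is already the best constant in Hardy's inequality
$\int_\Omega u^2d^{-2}\le4\int_\Omega|\nabla u|^2$ (see \cite{MMP}), so it cannot be
lowered.
\end{proof}

\appendix
\section{Uniform decay estimates}\label{sa}

Decay rates of individual solutions are studied in \cite[Appendix B]{CHLPW}. We need an
estimate that remains uniform as $\lambda\to\frac14$.

\begin{lemma}\label{lem-decay}
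Given $\lambda_1,c_1>0$, there are $\delta,t_0\in(0,1)$ and $C>0$ with the following
property. For every centered solution with $\lambda_1\le\lambda<\frac14$ and
$c\le c_1$, there is $A>0$ such that
\begin{equation}\label{decay}
\Big|\frac{u(t)}{At^\gamma}-1\Big|+\Big|\frac{u'(t)}{At^{\gamma-1}}-\gamma\Big|
\le Ct^\delta\le\frac14\qquad\text{for }0<t\le t_0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $u'=\int_t^\infty mu\ge\lambda\phi u$, we have $u\le ca^\lambda\le ct^\lambda$.
Hence $\eta(t)=t^2m(t)-\lambda$ satisfies $|\eta|\le Ct^\delta$ on $(0,1]$, with
$\delta=2\lambda_1$. For bounded continuous $g$ put
\[
(Sg)(t)=\int_0^t\tau^{-2\gamma}\int_0^\tau\sigma^{2\gamma-2}\eta(\sigma)g(\sigma)
\,d\sigma\,d\tau .
\]
As $2\gamma-1+\delta\ge\delta$, we have
$|Sg|+t|(Sg)'|\le Ct^\delta\|g\|_\infty$, with $C$ independent of $\gamma$. So there is
$t_0$, depending only on $\lambda_1$ and $c_1$, such that $g=1-Sg$ has a solution on
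$(0,t_0]$ with $|g-1|+t|g'|\le Ct^\delta$.

The function $w=t^\gamma g$ solves $w''=-mw$, and it satisfies \eqref{decay} with $A=1$
after decreasing $t_0$. A second solution is $w\int_t^{t_0}w^{-2}$. It is comparable to
$t^{1-\gamma}$ near $0$, so it is not $O(t^{1/2})$, because $\gamma>\frac12$. On the
other hand $u(t)^2\le t\int_0^\infty u'^2$. Therefore $u$ is a positive multiple of $w$.
\end{proof}

\end{document}
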